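\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm,dsfont}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\1}{\mathds 1}
\newcommand{\hh}{\mathfrak h}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathbf N}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\meff}{m_{\mathrm{eff}}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{lemma}[thrm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Effective mass of the Polaron in a crystal: the exponential rate}
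\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small {\bf Abstract.}
We prove that a self-trapped Polaron which feels the crystal lattice has an exponentially large effective mass at strong coupling. This holds for lattice models, and for the Fröhlich model in a class of periodic potentials that may be arbitrarily weak. When the Pekar minimizer is unique up to translations, the rate is the Agmon distance between its translates. For the Holstein model in three or more dimensions we determine the rate at every non-critical coupling and show that it jumps at the self-trapping threshold. We also find the exponential rate of the quasi-particle weight of the usual Fröhlich Polaron. It is strictly smaller than the one given by Pekar's product state.}
\end{quote}

\section{Introduction and results}

An electron in an ionic crystal displaces the ions around it, and it can only move by taking this distortion along. The compound object is called a Polaron, and one of the oldest questions about it is how heavy it is. We study this question for the Hamiltonians
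\begin{equation*}
H_\beta=\beta h+\N-\sqrt\beta\,\big(a(v_x)+a^*(v_x)\big),\qquad h=-\tfrac12\Delta+V,
\end{equation*}
on $L^2(\X)\otimes\mathcal F$. Here $x\in\X$ is the position of the electron, $\mathcal F$ is the bosonic Fock space over $L^2(\X)$ with vacuum $\Omega$ and number operator $\N$, and $v_x=v(\cdot-x)$. The parameter $\beta$ is the electronic energy scale in units of the phonon frequency, so that $\beta\to\infty$ describes a fixed crystal with heavy ions. We treat two cases.
\begin{itemize}
\item[(F)] \emph{The Fröhlich model.} Here $d=3$, $\X=\R^3$, $v(x)=\pi^{-3/2}|x|^{-2}$, and $V$ is bounded and $\Z^3$-periodic. For $V=0$ this is the Hamiltonian of \cite{BP23} with coupling constant $\alpha=\sqrt\beta$, lengths being measured in units of $1/\alpha$. We call $V$ \emph{attractive} if $V(x)=-\sum_{k\in2\pi\Z^3}c_k\cos(k\cdot x)$ with summable $c_k\ge0$ such that $\{k:c_k>0\}$ generates $2\pi\Z^3$. Examples are $-\eps\sum_i\cos(2\pi x_i)$ and periodic arrays of Gaussian wells.
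\item[(L)] \emph{Lattice models.} Here $\X=\Z^d$ with the counting measure, $\Delta$ is the discrete Laplacian, $V=0$, and $v\in\ell^2(\Z^d)$ is real with $\hat v\ne0$ almost everywhere. The choice $v=\sqrt\lambda\,\delta_0$ with $\lambda>0$ gives the \emph{Holstein model}.
\end{itemize}
For $z\in\Z^d$ let $\tau_zf=f(\cdot-z)$. The Hamiltonian commutes with the translations $(\mathcal T_z\Phi)(x)=\Gamma(\tau_z)\Phi(x-z)$. Its Bloch fiber $H_\beta(P)$ acts on the space $\mathcal H_P$ of functions $\Phi:\X\to\mathcal F$ with $\mathcal T_z\Phi=e^{-iP\cdot z}\Phi$, normed by $\|\Phi\|^2=\int_\Box\|\Phi(x)\|^2\,\dd x$, where $\Box=[0,1)^d\cap\X$. Let $E_\beta(P)=\inf\spec H_\beta(P)$. In the situations considered below and for large $\beta$, the energy $E_\beta(0)$ is a simple isolated eigenvalue (Corollary \ref{C:gap}), with normalized eigenvector $\Psi_\beta$. The effective mass and the quasi-particle weight are then defined by
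\begin{equation*}
\frac1{\meff(\beta)}=\frac{1}{\beta d}\,\Delta_PE_\beta(0),\qquad Z(\beta)=|\langle\Omega,\Psi_\beta\rangle|^2,
\end{equation*}
where $\Omega$ is viewed as a constant function of $x$.

For the Fröhlich model with $V=0$, the leading order of the energy was found by Donsker and Varadhan \cite{DV83} and by Lieb and Thomas \cite{LT97}. The mass took much longer. Lieb and Seiringer \cite{LS20} proved that it diverges. Betz and Polzer \cite{BP23} obtained the first rate, $\alpha^{2/5}$, from Spohn's formulation in terms of path measures \cite{Sp87} and the point process representation of Mukherjee and Varadhan \cite{MV20}. Sellke \cite{Se24} reached $\alpha^4$ up to logarithms, which were removed in \cite{BMSV23}. The formula $\meff\sim m_{\rm LP}\alpha^4$ of Landau and Pekar \cite{LP48} was finally established by Brooks and Seiringer \cite{BS24} and Brooks \cite{Br24}.

These results leave two questions open. The first concerns the crystal. At strong coupling the Polaron has radius $1/\alpha$, and at some point it must notice the lattice. Holstein \cite{Ho59} predicted that it then moves by tunnelling, and that its mass is \emph{exponentially} large. For short range coupling and $d\ge2$, this regime is expected to set in abruptly at a critical coupling \cite{EH76,KM93}. These predictions are the basis of small Polaron theory. They have been derived from two-site models, perturbation theory and numerics, see \cite{AKR94} and the review \cite{DA09}. On the rigorous side, Löwen \cite{Lo88} showed that there is no transition at finite $\beta$. We know of no proof of exponential growth in the limit $\beta\to\infty$.

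The second question concerns $Z$ for the Fröhlich model with $V=0$. In the point process representation, $Z$ is the probability that a given time is not covered by any interval. The bounds known to us are $e^{-C\alpha^2}\le Z\le1/\meff\le C\alpha^{-4}$, see \cite[Section 2]{BP23} and \cite[Theorem 3]{Po26}.

We answer both questions on the exponential scale. The answers are expressed in terms of classical fields $f\in\hh\coloneqq L^2(\X;\R)$. Put $U_f(x)=\langle v_x,f\rangle$ and
\begin{equation*}
e(f)=\inf\spec(h-2U_f),\qquad F(f)=\|f\|^2+e(f),\qquad e_*=\inf F .
\end{equation*}
Thus $F$ is the Pekar functional. We write $\M$ for its set of minimizers, and say that the electron is \emph{self-trapped} if $e_*<e(0)$. This always holds in case (F), see Lemma \ref{L:pekar}. In the Holstein model it holds if and only if
\begin{equation*}
\lambda>\lambda_c\coloneqq\inf_{\|\psi\|_2=1}\langle\psi,h\psi\rangle/\|\psi\|_4^4,
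\end{equation*}
and $\lambda_c>0$ exactly when $d\ge2$ \cite{We99}. The Agmon distance of two fields is
\begin{equation*}
D(f,f')=\inf\Big\{\int_0^1 2\sqrt{F(g_t)-e_*}\,\|\dot g_t\|\,\dd t:\ g\in H^1([0,1];\hh),\ g_0=f,\ g_1=f'\Big\}.
\end{equation*}

\begin{thrm}\label{T:mass}
Assume that the electron is self-trapped.
\begin{enumerate}
\item[(a)] In case {\rm(L)}, and in case {\rm(F)} with attractive $V$,
\begin{equation*}
0<\liminf_{\beta\to\infty}\tfrac1\beta\log\meff(\beta)\le\limsup_{\beta\to\infty}\tfrac1\beta\log\meff(\beta)<\infty .
\end{equation*}
\item[(b)] In either case, if $\M=\{\tau_z\varphi:z\in\Z^d\}$ for some $\varphi$, then
\begin{equation}\label{E:main}
\lim_{\beta\to\infty}\tfrac1\beta\log\meff(\beta)=S\coloneqq\inf_{z\ne0}D(\varphi,\tau_z\varphi)>0,
\end{equation}
and $\frac1\beta\log(E_\beta(P)-E_\beta(0))\to-S$ for almost every $P$.
\item[(c)] There is $\eps_0>0$ such that the hypothesis of {\rm(b)} holds in case {\rm(F)} for every attractive $V$ with $\|V\|_\infty\le\eps_0$.
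\end{enumerate}
\end{thrm}

So an arbitrarily weak attractive potential $V$ turns the Landau--Pekar law $\alpha^4$ into $e^{(S+o(1))\alpha^2}$. For the Holstein model we obtain the self-trapping transition of the mass.

\begin{thrm}\label{T:holstein}
In the Holstein model with $d\ge3$, the limit $S(\lambda)=\lim_{\beta\to\infty}\frac1\beta\log\meff(\beta)$ exists for every $\lambda\ne\lambda_c$. It vanishes for $\lambda<\lambda_c$. For $\lambda>\lambda_c$ it is given by \eqref{E:main} and satisfies $c\lambda\le S(\lambda)\le\lambda$ with a universal $c>0$. In particular, it jumps at $\lambda_c$.

For $d=1$, formula \eqref{E:main} holds for all but countably many $\lambda>0$. For $d=2$ the limit vanishes if $\lambda<\lambda_c$. In every dimension \eqref{E:main} holds for large $\lambda$, and $S(\lambda)=\lambda-O(\log\lambda)$ as $\lambda\to\infty$.
\end{thrm}

The last statement recovers Holstein's band narrowing factor $e^{-\beta\lambda}$.

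\begin{thrm}\label{T:Z}
For the Fröhlich model with $V=0$ and any $\varphi\in\M$,
\begin{equation}\label{E:Z}
\lim_{\beta\to\infty}\tfrac1\beta\log Z(\beta)=-R,\qquad R\coloneqq2\inf_{f\in\hh}\big\{\|f\|^2+D(f,\varphi)\big\},
\end{equation}
and $0.88\,\|\varphi\|^2<R<\|\varphi\|^2$. Formula \eqref{E:Z} also holds in the situation of Theorem \ref{T:mass}{\rm(b)}.
\end{thrm}

The coherent state in Pekar's ansatz has vacuum weight $e^{-\alpha^2\|\varphi\|^2}$. The true weight is therefore exponentially larger. We do not determine any of the subexponential prefactors. If there are inequivalent minimizers, we only obtain upper and lower rates for the mass, given in \eqref{E:Spm} below.

Formula \eqref{E:main} is the analogue of Simon's theorem \cite{Si84} on the lowest band of a periodic Schrödinger operator, see also \cite{HS84}. Agmon distances in quantum field theory were studied by Aida \cite{Ai12}. The finite dimensional proofs do not carry over. Typical configurations of the quantum field do not lie in $\hh$, its transition probabilities have no densities, and the electron need not stay bound while the field tunnels. Our proof makes no assumption on the optimal path and does not use the Born--Oppenheimer approximation.

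\section{Field path representation}\label{S:rep}

From now on $\beta\ge1$, and we mostly drop it from the notation. Constants $C,c>0$ and terms $o(\beta)$ may depend on the model and on quantities that are kept fixed as $\beta\to\infty$, such as the time $T$. We write $w(x-y)=\langle v_x,v_y\rangle$, so that $w(x)=1/|x|$ in case (F).

We realize $\mathcal F$ as $L^2(\mathcal Q,\nu)$ in such a way that $\Omega=1$ and the fields $\xi(f)=a(f)+a^*(f)$, $f\in\hh$, are centered Gaussian variables with covariance $\langle f,f'\rangle$, see \cite{LHB11}. Moduli, inequalities and $L^p$-norms of vectors refer to this realization. The operators $\Gamma(\tau_z)$ are induced by measure preserving maps. The Weyl operators
\begin{equation*}
(W(f)A)(\xi)=e^{\sqrt\beta\,\xi(f)-\beta\|f\|^2}A(\xi-2\sqrt\beta f),\qquad f\in\hh,
\end{equation*}
are unitary, preserve positivity, and satisfy $W(f)W(f')=W(f+f')$. The operators $e^{-t\N}$ form the semigroup of the stationary Ornstein--Uhlenbeck process with $\mathbf E[\xi_s(f)\xi_t(f')]=e^{-|t-s|}\langle f,f'\rangle$. For $A,A'\ge0$, the inequalities of Borell \cite{Bo82} and Nelson \cite{Ne73} state that
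\begin{equation}\label{E:hyper}
\|A\|_{1-e^{-T}}\|A'\|_{1-e^{-T}}\le\langle A,e^{-T\N}A'\rangle\le\|A\|_{1+e^{-T}}\|A'\|_{1+e^{-T}} .
\end{equation}

Fix $T>0$. On $\G=H^1([0,T];\hh)$ we use the two inner products
\begin{equation*}
(g,k)_\G=\int_0^T\big(\langle\dot g_t,\dot k_t\rangle+\langle g_t,k_t\rangle\big)\dd t,\qquad (g,k)_*=(g,k)_\G+\langle g_0,k_0\rangle+\langle g_T,k_T\rangle .
\end{equation*}
Define $B:\G\to\G$ by $(Bk,g)_*=(k,g)_\G$. It acts on the time variable only, and $\|Bk\|_*\le\|k\|_\G$. An integration by parts shows that the Cameron--Martin space of $(\xi_t)_{0\le t\le T}$ is $\G$ with the inner product $\frac12(\cdot,\cdot)_*$. Let $I(k)$ be the Paley--Wiener integral of $2Bk$. This is the centered Gaussian variable that increases by $(k,g)_\G$ when $\xi$ is shifted by $g\in\G$. Its variance is $2\|Bk\|_*^2\le2\|k\|_\G^2$.

\begin{lemma}\label{L:CM}
For $k\in\G$ and $A,A'\in\mathcal F$,
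\begin{equation*}
\mathbf E\big[\overline{A(\xi_0)}\,e^{\sqrt\beta I(k)}A'(\xi_T)\big]=e^{\beta\|k\|_\G^2}\big\langle W(k_0)^*A,\,e^{-T\N}W(k_T)^*A'\big\rangle .
\end{equation*}
\end{lemma}

\begin{proof}
Substitute $\xi+2\sqrt\beta k$ for $\xi$. This adds $2\beta\|k\|_\G^2$ to $\sqrt\beta I(k)$ and produces the Cameron--Martin density $\exp\big(-\sqrt\beta\,[I(k)+\xi_0(k_0)+\xi_T(k_T)]-\beta\|k\|_*^2\big)$. The terms $I(k)$ cancel, and the boundary terms make up the two Weyl operators.
\end{proof}

Let $X$ be the Markov process on $\X$ with generator $\frac\beta2\Delta$, and let $\mathbb P_x$ be its law when started at $x$. Let $G$ be the Neumann Green function of $1-\partial_t^2$ on $[0,T]$. If $v\in\hh$, we define the \emph{field path} of $X$ by $g^X_t=\int_0^TG(t,s)v_{X_s}\dd s$. It is characterized by
\begin{equation}\label{E:gX}
(g^X,g)_\G=\int_0^TU_{g_t}(X_t)\,\dd t,\qquad g\in\G .
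\end{equation}
In case (F) we have $v\notin\hh$. There we let $\Pi_\Lambda$ be the projection onto wave numbers at most $\Lambda$, and let $g^{X,\Lambda}$ be the field path for the coupling $\Pi_\Lambda v$. In case (L) we put $\Pi_\Lambda=1$.

\begin{lemma}\label{L:moments}
Almost surely $g^X=\lim_{\Lambda\to\infty}g^{X,\Lambda}$ exists in $\G$, and \eqref{E:gX} holds almost surely for each $g$. For $p>0$,
\begin{equation*}
\E_x e^{p\beta\|g^X-g^{X,\Lambda}\|_\G^2}\le2e^{Cp^4\Lambda^{-2}\beta},\qquad \E_xe^{4\beta\|g^X\|_\G^2}+\E_xe^{\sup_{t\le T}|X_t-x|}\le e^{C\beta}.
\end{equation*}
\end{lemma}

\begin{proof}
The bound on the displacement follows from Doob's inequality. Since $\|g^{X,\Lambda}\|_\G$ is bounded for fixed $\Lambda$, only case (F) remains. For $\Lambda'>\Lambda$ we have $\|g^{X,\Lambda'}-g^{X,\Lambda}\|_\G^2=\iint G(t,s)q(X_t-X_s)\,\dd s\,\dd t$, where $\hat q(k)=4\pi|k|^{-2}\1_{\{\Lambda<|k|\le\Lambda'\}}$ and hence $\|q\|_2\le C\Lambda^{-1/2}$. By Jensen's inequality in the earlier of the two times,
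\begin{equation*}
\E_xe^{p\beta\|g^{X,\Lambda'}-g^{X,\Lambda}\|_\G^2}\le\E_0\exp\Big(Cp\beta\int_0^T|q(X_t)|\,\dd t\Big).
\end{equation*}
Moreover $\sup_y\E_y\int_0^s\beta|q(X_t)|\dd t\le C(\beta s)^{1/4}\|q\|_2$. Khasminskii's lemma, applied on time steps of length $s=c\Lambda^2p^{-4}/\beta$, bounds the right hand side by $2^{1+T/s}$. The increments of $\Lambda\mapsto g^{X,\Lambda}$ are orthogonal, so monotone convergence gives the existence of the limit and the moment bounds. Finally, \eqref{E:gX} passes to the limit because $\|U_f\|_6\le C\|f\|$.
\end{proof}

We now define the positivity preserving operator
\begin{equation}\label{E:M}
M_T(X)=\exp\Big(-\beta\int_0^TV(X_t)\,\dd t+\beta\|g^X\|_\G^2\Big)\,W(g^X_0)\,e^{-T\N}\,W(g^X_T)^* .
\end{equation}

\begin{prop}\label{P:FK}
For $\Phi,\Phi'\in\mathcal H_P$,
\begin{equation}\label{E:FK}
\langle\Phi,e^{-TH(P)}\Phi'\rangle=\int_\Box\dd x\ \E_x\big\langle\Phi(X_0),M_T(X)\Phi'(X_T)\big\rangle .
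\end{equation}
The same formula with $\X$ in place of $\Box$ holds for $e^{-TH}$. Concatenation of paths corresponds to multiplication of the operators $M$, time reversal to taking the adjoint, and $M_T(X+z)=\Gamma(\tau_z)M_T(X)\Gamma(\tau_z)^*$.
\end{prop}

\begin{proof}
For $v\in\hh$, equation \eqref{E:gX} says that $\int_0^T\xi_t(v_{X_t})\dd t=I(g^X)$. By Lemma \ref{L:CM}, \eqref{E:FK} is then the Feynman--Kac--Nelson formula \cite{LHB11}. The other statements express the Markov property, the reversibility and the translation invariance of $\xi$.

In case (F), the Hamiltonians with coupling $\Pi_\Lambda v$ converge in the resolvent sense by the commutator estimate of Lieb and Yamazaki \cite{LY58}, which applies equally in each fiber. The operators \eqref{E:M} converge strongly, and their norms are at most $e^{C\beta+\beta\|g^X\|_\G^2}$. This bound is integrable and depends only on the increments of $X$, so dominated convergence applies.
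\end{proof}

It follows that $\langle\Phi,e^{-TH(P)}\Phi\rangle\le\langle|\Phi|,e^{-TH(0)}|\Phi|\rangle$, and hence that $E(P)\ge E(0)$. The trial states $\psi\otimes W(f)\Omega$ give
\begin{equation}\label{E:Eup}
E(0)\le\inf\spec H\le\beta e_* .
\end{equation}
We write $K_T=e^{-T(H-E(0))}$ and $K_T(P)=e^{-T(H(P)-E(0))}$. For a unit vector $\Phi\ge0$ in $\mathcal H_0$ we define a measure on paths by
\begin{equation*}
\Q_T^\Phi(\mathcal B)=e^{TE(0)}\int_\Box\dd x\ \E_x\big[\1_{\mathcal B}\,\langle\Phi(X_0),M_T(X)\Phi(X_T)\rangle\big].
\end{equation*}
Its total mass is $\langle\Phi,K_T(0)\Phi\rangle\le1$. For $\Phi=\Omega$ and $V=0$ it is a multiple of the usual Polaron path measure with weight $\exp(\frac\beta2\iint e^{-|t-s|}w(X_t-X_s))$. The function $\|\Phi(x)\|$ is periodic, and $X$ preserves the uniform measure modulo $\Z^d$. Hence the Cauchy--Schwarz inequality and Lemma \ref{L:moments} yield
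\begin{equation}\label{E:apriori}
\Q_T^\Phi(\mathcal B)\le e^{C\beta}\sup_{x\in\Box}\mathbb P_x(\mathcal B)^{1/4}.
\end{equation}

The proof of Theorem \ref{T:mass} consists of three steps.
\begin{enumerate}
\item We show that the Pekar minimizers are pinned to lattice sites. This uses a rearrangement in Fourier space.
\item We show that the cost of a field path is given by its classical action. The upper bound comes from the norm of \eqref{E:M}. The lower bound comes from \eqref{E:hyper}, which takes the place of a Harnack inequality.
\item We bound $E(P)$ from above by giving each electron path a phase according to the site around which it spends its time. We bound $E(P)$ from below by showing that the phase of any state in $\mathcal H_P$ has to change along a tunnelling path.
\end{enumerate}

\section{Properties of the Pekar functional}

For $\psi\in H^1(\X)$ let $\sigma_\psi=\int|\psi(x)|^2v_x\,\dd x$ and $\mathcal E(\psi)=\langle\psi,h\psi\rangle-\|\sigma_\psi\|^2$. For $\|\psi\|=1$ we have
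\begin{equation}\label{E:square}
\langle\psi,(h-2U_f)\psi\rangle+\|f\|^2=\mathcal E(\psi)+\|f-\sigma_\psi\|^2 .
\end{equation}
In particular $e_*=\inf_{\|\psi\|=1}\mathcal E(\psi)$. The following facts are of a standard type \cite{Li77,Li84}.

\begin{lemma}\label{L:pekar}
The functional $F$ is continuous and bounded on bounded sets. In case {\rm(F)} the electron is self-trapped. Whenever it is self-trapped, the following holds.
\begin{enumerate}
\item[(a)] Every minimizing sequence of $F$ has a subsequence that converges after lattice translations. Hence $\M$ is nonempty and bounded, and for $\eta>0$
\[c_\eta\coloneqq\inf\{F(f)-e_*:\dist(f,\M)\ge\eta\}>0.\]
\item[(b)] For $\varphi\in\M$, the number $e(\varphi)$ is a simple isolated eigenvalue of $h-2U_\varphi$. Its normalized eigenfunction $\psi>0$ minimizes $\mathcal E$ and satisfies $\sigma_\psi=\varphi$ and $e^{c|x|}\psi\in L^2$. The potential $U_\varphi$ is bounded and vanishes at infinity.
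\end{enumerate}
\end{lemma}

\begin{proof}
For normalized $\psi$ we have $\|\sigma_\psi\|^2\le C\|\psi\|_{H^1}$, in case (F) by Hardy's inequality. So the concave function $e$ is bounded on bounded sets, and thus continuous. In case (F), multiply the periodic ground state of $h$ by a cutoff at scale $L$. This gives $e_*\le e(0)+CL^{-2}-cL^{-1}$, which is less than $e(0)$ for large $L$.

(a) If $F(f_j)\to e_*$, then by \eqref{E:square} there are unit vectors $\psi_j$ with $\mathcal E(\psi_j)\to e_*$ and $\|f_j-\sigma_{\psi_j}\|\to0$. They are bounded in $H^1$, and $\liminf\|\sigma_{\psi_j}\|^2\ge e(0)-e_*>0$. As $w$ vanishes at infinity, $\sup_z\int_{\Box+z}|\psi_j|^2$ stays away from zero. After translating and passing to a subsequence, $\psi_j\rightharpoonup\psi\ne0$, and by local compactness $\mathcal E(\psi_j)=\mathcal E(\psi)+\mathcal E(\psi_j-\psi)+o(1)$. Every $\chi$ with $\|\chi\|^2=m\in(0,1]$ satisfies
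\[\mathcal E(\chi)=m\,\mathcal E(\chi/\sqrt m)+(m^{-1}-1)\|\sigma_\chi\|^2\ge me_*+(m^{-1}-1)\|\sigma_\chi\|^2.\]
Applying this to $\psi$ and to $\psi_j-\psi$ gives $\|\psi\|=1$. Thus $\psi_j\to\psi$ in $L^2$, and $f_j\to\sigma_\psi$.

(b) The potential $U_\varphi$ is relatively compact and $e(\varphi)\le e_*<e(0)$. The Perron--Frobenius and Combes--Thomas arguments give the spectral statements and the decay. Equation \eqref{E:square} shows that $\psi$ is a minimizer with $\sigma_\psi=\varphi$. Finally, $U_\varphi=w*\psi^2$.
\end{proof}

The \emph{action} of a path $g\in\G$ is
\begin{equation*}
\A_T(g)=\int_0^T\big(\|\dot g_t\|^2+F(g_t)-e_*\big)\dd t=\|g\|_\G^2+\int_0^Te(g_t)\,\dd t-Te_* .
\end{equation*}
The distance $D(f,f')$ is the infimum of $\A_T(g)$ over all $T$ and all paths from $f$ to $f'$. One inequality is $a^2+b^2\ge2ab$. For the other, run a given curve at speed $\sqrt{F-e_*+\eps}$. By \eqref{E:square} and integration along a segment,
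\begin{equation}\label{E:near}
F(f)-e_*\le\|f-\varphi\|^2,\qquad D(f,\varphi)\le\|f-\varphi\|^2\qquad\text{for }\varphi\in\M .
\end{equation}

We say that the minimizers are \emph{pinned} if $\M=\bigcup_z\tau_z\M_0$ for some set $\M_0$, and there are $\varphi^\circ\in\M_0$ and $\kappa>0$ such that
\begin{equation}\label{E:pinned}
\langle\varphi,\varphi^\circ-\tau_z\varphi^\circ\rangle\ge\kappa\qquad\text{for all }\varphi\in\M_0,\ z\ne0 .
\end{equation}
Under the hypothesis of Theorem \ref{T:mass}(b) this holds with $\M_0=\{\varphi\}$, by the Cauchy--Schwarz inequality and because $\tau_z\varphi\rightharpoonup0$ as $|z|\to\infty$. In general we use the Fourier rearrangement studied by Lenzmann and Sok \cite{LS21}. Call a minimizer $\psi$ of $\mathcal E$ \emph{centered} if the Fourier transform of $|\psi|^2$ is nonnegative.

\begin{lemma}\label{L:pinned}
Under the hypotheses of Theorem \ref{T:mass}{\rm(a)} the minimizers are pinned, with $\M_0=\{\sigma_\psi:\psi\text{ a centered minimizer}\}$.
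\end{lemma}

\begin{proof}
Let $\psi$ be a minimizer and let $\psi^\#$ have Fourier transform $|\hat\psi|$. The two functions have the same norm and the same kinetic energy. Their densities $\rho$ and $\rho^\#$ satisfy $|\hat\rho|\le\hat\rho^\#$, since $\hat\rho(q)=c\int\hat\psi(k+q)\overline{\hat\psi(k)}\,\dd k$. Now $\|\sigma_\psi\|^2=c\int|\hat v|^2|\hat\rho|^2$, and in case (F) $\int V\rho=-\sum_kc_k\operatorname{Re}\hat\rho(k)$. So $\psi^\#$ is a centered minimizer, and there is equality in both terms. In particular $|\hat\rho|=\hat\rho^\#$, first almost everywhere and then everywhere by continuity.

The function $\hat\psi$ is real analytic, hence nonzero almost everywhere, and so $\hat\rho^\#>0$. Equality in the triangle inequality means that the phase $\vartheta=\hat\psi/|\hat\psi|$ satisfies $\vartheta(k+q)=\chi(q)\vartheta(k)$ for every $q$ and almost every $k$, with $\chi=\hat\rho/\hat\rho^\#$. Therefore $\chi$ is a continuous character, $\chi(q)=e^{-iq\cdot y}$ with $y\in\X$, and $\rho=\rho^\#(\cdot-y)$. In case (F), equality in the potential term forces $e^{-ik\cdot y}=1$ whenever $c_k>0$, so that $y\in\Z^3$. This proves $\M=\bigcup_z\tau_z\M_0$.

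Fix $\varphi^\circ\in\M_0$, with density $\rho^\circ$. For $\varphi\in\M_0$ with density $\rho$, the function
\[z\mapsto\langle\varphi,\tau_z\varphi^\circ\rangle=c\int|\hat v|^2\hat\rho\,\hat\rho^\circ\cos(q\cdot z)\,\dd q\]
has a strict positive maximum at $0$ and vanishes at infinity. Hence the continuous function $\varphi\mapsto\inf_{z\ne0}\langle\varphi,\varphi^\circ-\tau_z\varphi^\circ\rangle$ is positive on $\M_0$, and it remains to see that $\M_0$ is compact. Given $\varphi_j\in\M_0$, a subsequence satisfies $\tau_{z_j}\varphi_j\to\varphi\in\M_0$ for suitable $z_j$. The functions $z\mapsto\langle\tau_{z_j}\varphi_j,\tau_z\varphi^\circ\rangle$ are maximal at $z_j$ and converge uniformly. So $z_j=0$ for large $j$.
\end{proof}

For pinned minimizers we define
\begin{equation}\label{E:Spm}
S^-=\inf_{z\ne0}\ \inf_{\varphi,\varphi'\in\M_0}D(\varphi,\tau_z\varphi'),\qquad S^+=\sup_{\varphi\in\M}\ \inf_{z\ne0}D(\varphi,\tau_z\varphi).
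\end{equation}
Then $0<S^-\le S^+<\infty$. Finiteness follows from \eqref{E:near}. By \eqref{E:pinned}, the sets $\tau_z\M_0$ have mutual distance at least $3\eta\coloneqq\kappa/\|\varphi^\circ\|$. A path between two of them crosses the shell where the distance to the first lies in $[\eta,2\eta]$, so $S^-\ge2\eta\sqrt{c_\eta}$.

\section{Estimation of the semigroup}

We begin with an electron in a prescribed field.

\begin{lemma}\label{L:electron}
Let $g\in\Pi_\Lambda\G$ for some $\Lambda$, and let $p(x,y)$ be the kernel of the operator $b\mapsto\E_x\big[e^{-\beta\int_0^T(V-2U_{g_t})(X_t)\dd t}\,b(X_T)\big]$. Its norm on $L^2(\X)$ is at most $e^{-\beta\int_0^Te(g_t)\dd t}$. If $g$ is fixed and $r_\beta=o(\beta)$, then $p(x,y)\ge e^{-\beta\int_0^Te(g_t)\dd t-o(\beta)}$ uniformly for $|x|,|y|\le r_\beta$.
\end{lemma}

\begin{proof}
The map $t\mapsto U_{g_t}$ is continuous in the supremum norm. A piecewise constant approximation changes $p$ by a factor between $e^{-\eps\beta}$ and $e^{\eps\beta}$, with $\eps$ as small as we like. By the Markov property we may thus assume that $g_t=f$ is constant, and then the norm bound is clear.

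For the lower bound, choose a bounded and compactly supported unit vector $\chi\ge0$ with energy at most $e(f)+\eps$. By Jensen's inequality, $\langle\chi,e^{-t\beta(h-2U_f)}\chi\rangle\ge e^{-t\beta(e(f)+\eps)}$. We use this with $t=T-2\eps$. In the first and last $\eps$ units of time we bound the potential by a constant, and use that the free transition density over a distance $o(\beta)$ is at least $e^{-o(\beta)}$. This gives $p(x,y)\ge e^{-\beta Te(f)-C\eps\beta-o(\beta)}$.
\end{proof}

Next we show that, up to a negligible event, there are only polynomially many field paths. For $g\in\G$ let
\[\mathcal B_\delta(g)=\big\{\|g^X-g\|_\G\le\delta,\ \sup\nolimits_{t\le T}|X_t|\le\beta^2\big\}.\]

\begin{lemma}\label{L:net}
Given $T,\delta,b>0$, there are $\Lambda$ and sets $\mathcal N_\beta\subset\Pi_\Lambda\G$ with $|\mathcal N_\beta|\le C\beta^C$ such that, for large $\beta$ and all unit vectors $\Phi\ge0$ in $\mathcal H_0$, the complement of $\bigcup_{g\in\mathcal N_\beta}\mathcal B_\delta(g)$ has $\Q_T^\Phi$-measure at most $e^{-b\beta}$. For $g\in\mathcal N_\beta$,
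\begin{equation}\label{E:ball}
\Q_T^\Phi(\mathcal B_\delta(g))\le C\beta^d\exp\big(T(E(0)-\beta e_*)-\beta\A_T(g)+\beta\delta^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:moments} with $p$ large and then $\Lambda$ large. By \eqref{E:apriori}, outside a set of measure $e^{-b\beta}$ we have $\sup_t|X_t|\le\beta^2$ and $\|g^X-g^{X,\Lambda}\|_\G\le\delta/3$. We approximate $g^{X,\Lambda}$ by Maurey's sampling argument \cite{Pi81}. The vectors $k_{s,y}=T\,G(\cdot,s)\Pi_\Lambda v_y\in\G$ are bounded, and uniformly continuous in $(s,y)$. If $s_1,\dots,s_m$ are independent and uniform on $[0,T]$, then $\frac1m\sum_ik_{s_i,X_{s_i}}$ has mean $g^{X,\Lambda}$ and variance at most $C/m$. So, for some $m$ independent of $\beta$ and $X$, one such average lies within $\delta/3$ of $g^{X,\Lambda}$. With a further error $\delta/3$, the points $(s_i,X_{s_i})$ can be moved to a grid with $O(\beta^{2d})$ points. Let $\mathcal N_\beta$ consist of all averages over $m$ grid points.

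On $\mathcal B_\delta(g)$ we have $\|g^X\|_\G^2\le2(g^X,g)_\G-\|g\|_\G^2+\delta^2$. By \eqref{E:M} and \eqref{E:gX},
\[\|M_T(X)\|\le\exp\Big(-\beta\int_0^T(V-2U_{g_t})(X_t)\,\dd t-\beta\|g\|_\G^2+\beta\delta^2\Big).\]
The function $\|\Phi(x)\|\1_{\{|x|\le\beta^2\}}$ has $L^2$-norm at most $C\beta^d$. Now \eqref{E:ball} follows from Lemma \ref{L:electron}.
\end{proof}

\begin{prop}\label{P:LDP}
We have $E(0)=\beta e_*+o(\beta)$. For fixed $T,a,\delta>0$, uniformly in the unit vector $\Phi\ge0$,
\[\Q_T^\Phi\big(\dist(g^X,\{\A_T\le a\})>\delta\big)\le e^{-\beta a+o(\beta)} .\]
\end{prop}

\begin{proof}
Choose $\Phi$ such that $\Q_1^\Phi$ has mass at least $1/2$, and sum \eqref{E:ball} over $\mathcal N_\beta$. Since $\A_1\ge0$, we get $E(0)\ge\beta e_*-\beta\delta^2-o(\beta)$ for every $\delta>0$. With \eqref{E:Eup} this proves the first claim. For the second, apply Lemma \ref{L:net} with $b=a$ and a small $\delta'\le\delta$. If $\mathcal B_{\delta'}(g)$ meets the event in question, then $\A_T(g)>a$. So the event has measure at most $e^{-\beta a+\beta\delta'^2+o(\beta)}$.
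\end{proof}

For the lower bounds we work along sequences $\beta\to\infty$. We say that nonnegative vectors $\Theta=\Theta_\beta\in L^2(\X;\mathcal F)$ \emph{charge} the field $f$ if they are supported in balls $\{|x|\le r_\beta\}$ with $r_\beta=o(\beta)$, and
\[\|\Theta\|\le e^{o(\beta)},\qquad\int_\X\langle W(f)\Omega,\Theta(x)\rangle\,\dd x\ge e^{-o(\beta)} .\]
An \emph{almost ground state} is a unit vector $\Phi\ge0$ in $\mathcal H_0$ with $\langle\Phi,H(0)\Phi\rangle\le E(0)+\frac12$. By the \emph{subcritical case} we mean the Holstein model with $\lambda<\lambda_c$. There $e_*=0$, and we put $\M=\{0\}$ and $S^+=0$.

\begin{prop}\label{P:charge}
Assume that the electron is self-trapped or that we are in the subcritical case. Let $\Phi=\Phi_\beta$ be almost ground states. Then along a subsequence there are $\varphi\in\M$ and $r_\beta=o(\beta)$ such that $\1_{\{|x|\le r_\beta\}}\Phi$ charges $\varphi$.
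\end{prop}

\begin{proof}
Assume self-trapping and let $T=1$. By Jensen's inequality, $\Q_1^\Phi$ has mass at least $e^{-1/2}$. For fixed $\delta$, Lemma \ref{L:net} provides a path $g$ with $\Q_1^\Phi(\mathcal B_\delta(g))\ge c\beta^{-C}$, and \eqref{E:ball} then shows that $\A_1(g)\le\delta^2+o(1)$. Letting $\delta=\delta_\beta$ tend to zero slowly, we find paths $g=g^\beta$ with
\[\Q_1^\Phi(\mathcal B_{\delta}(g))\ge e^{-o(\beta)},\qquad\A_1(g)\to0.\]
By Lemma \ref{L:pekar}(a), along a subsequence some translates $\tau_{z_\beta}g$ converge in $\G$ to a constant path $\varphi\in\M$. We shift the electron paths by $z_\beta$, which does not change their weight. They then stay in the ball $\mathsf B$ of radius $\beta^2$ around $z_\beta$ and satisfy $\|g^X-\varphi\|_\G=o(1)$.

Put $A_x=\1_{\mathsf B}(x)W(\varphi)^*\Phi(x)$ and $b(x)=\|A_x\|_{3/2}$. Let $p=1+e^{-1}<3/2$. A change of variables and Hölder's inequality give
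\[\|W(f)A\|_p^p=\int(W(-f)\Omega)^{2-p}|A|^p\,\dd\nu\le e^{C\beta\|f\|^2}\|A\|_{3/2}^p .\]
We use this with $f=\varphi-g^X_0$ and $f=\varphi-g^X_1$, together with the upper bound in \eqref{E:hyper}. On the paths under consideration we obtain
\[\langle\Phi(X_0),M_1(X)\Phi(X_1)\rangle\le e^{-\beta\int_0^1(V-2U_\varphi)(X_t)\dd t-\beta\|\varphi\|^2+o(\beta)}\,b(X_0)b(X_1).\]
Since $E(0)\le\beta e(\varphi)+\beta\|\varphi\|^2$, integration and Lemma \ref{L:pekar}(b) yield
\[e^{-o(\beta)}\le\big\langle b,e^{-\beta(h-2U_\varphi-e(\varphi))}b\big\rangle\le\langle\psi,b\rangle^2+e^{-c\beta}\|b\|^2 .\]
Here $\|b\|^2\le\int\|A_x\|_2^2\,\dd x\le C\beta^{2d}$, so $\langle\psi,b\rangle\ge e^{-o(\beta)}$. By the exponential decay of $\psi$, this remains true if the integral is restricted to a suitable ball of radius $r_\beta=o(\beta)$. Finally $b(x)\le\|A_x\|_1^{1/3}\|A_x\|_2^{2/3}$, and so
\[e^{-o(\beta)}\le\|\psi\|_3\Big(\int_{|x|\le r_\beta}\|A_x\|_1\,\dd x\Big)^{1/3}\Big(\int\|A_x\|_2^2\,\dd x\Big)^{1/3}.\]
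As $\|A_x\|_1\le\langle W(\varphi)\Omega,\Phi(x)\rangle$, the claim follows.

In the subcritical case choose $\eps>0$ with $\lambda/(1-\eps)\le\lambda_c$. Then $H-\eps\N$ is $1-\eps$ times the Holstein Hamiltonian with parameters $\beta/(1-\eps)$ and $\lambda/(1-\eps)$. By Proposition \ref{P:LDP}, $H(0)-\eps\N\ge-o(\beta)$. So the unit vector $A=\Phi(0)$ satisfies $\langle A,\N A\rangle=o(\beta)$. Jensen's inequality and the logarithmic Sobolev inequality $\int A^2\log A\,\dd\nu\le\langle A,\N A\rangle$ of Gross \cite{Gr75} give $\langle\Omega,A\rangle\ge\exp(-\int A^2\log A\,\dd\nu)\ge e^{-o(\beta)}$.
\end{proof}

\begin{prop}\label{P:tunnel}
Let $g\in\G$. If $\Theta$ charges $g_0$ and $\Theta'$ charges $g_T$, then
\[\langle\Theta,K_T\Theta'\rangle\ge e^{-\beta\A_T(g)-o(\beta)} .\]
\end{prop}

\begin{proof}
Put $A_x=W(g_0)^*\Theta(x)$ and $A'_x=W(g_T)^*\Theta'(x)$. The nonnegative function $(x,\xi)\mapsto A_x(\xi)$ is supported on a set of measure $O(\beta^d)$. Its integral is at least $e^{-o(\beta)}$ and its $L^2$-norm is at most $e^{o(\beta)}$. By the second moment method and Fubini's theorem, there are a set $\Sigma\subset\{|x|\le r_\beta\}$ and sets $\mathcal Q_x\subset\mathcal Q$ such that, uniformly in $x\in\Sigma$,
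\[|\Sigma|\ge e^{-o(\beta)},\qquad\nu(\mathcal Q_x)\ge e^{-o(\beta)},\qquad A_x\ge e^{-o(\beta)}\1_{\mathcal Q_x}.\]
Define $\Sigma'$ and $\mathcal Q'_y$ in the same way. Lemma \ref{L:CM} with $k=g^X-g$ gives
\begin{multline*}
\langle\Theta(X_0),M_T(X)\Theta'(X_T)\rangle\\
=e^{-\beta\int_0^TV(X_t)\dd t+2\beta(g^X,g)_\G-\beta\|g\|_\G^2}\ \mathbf E\big[A_{X_0}(\xi_0)\,e^{\sqrt\beta I(k)}A'_{X_T}(\xi_T)\big].
\end{multline*}
Fix $b,\eps>0$ and suppose that $X_0\in\Sigma$, $X_T\in\Sigma'$ and $\|g^X\|_\G\le b$. By the lower bound in \eqref{E:hyper}, the event $\{\xi_0\in\mathcal Q_{X_0},\,\xi_T\in\mathcal Q'_{X_T}\}$ has probability at least $e^{-o(\beta)}$. The event $\{\sqrt\beta I(k)<-\eps\beta\}$ has probability at most $e^{-c\beta}$, because the variance of $I(k)$ is bounded. Hence the expectation $\mathbf E[\cdots]$ is at least $e^{-\eps\beta-o(\beta)}$.

Choose $\Lambda$ such that $\tilde g=\Pi_\Lambda g$ satisfies $2b\|g-\tilde g\|_\G\le\eps$ and $\int e(\tilde g_t)\dd t\le\int e(g_t)\dd t+\eps$. Using $E(0)=\beta e_*+o(\beta)$, we get
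\begin{multline*}
\langle\Theta,K_T\Theta'\rangle\ge e^{\beta(Te_*-\|g\|_\G^2-2\eps)-o(\beta)}\\
\times\int_\Sigma\dd x\ \E_x\Big[e^{-\beta\int_0^T(V-2U_{\tilde g_t})(X_t)\dd t}\,\1_{\Sigma'}(X_T)\1_{\{\|g^X\|_\G\le b\}}\Big].
\end{multline*}
Without the last indicator, the integral is at least $e^{-\beta\int e(g_t)\dd t-\eps\beta-o(\beta)}$ by Lemma \ref{L:electron}. Since $2(g^X,\tilde g)_\G\le\|g\|_\G^2+\|g^X\|_\G^2$, Lemma \ref{L:moments} shows that paths with $\|g^X\|_\G>b$ contribute at most $e^{(C-b^2)\beta}$, where $C$ depends neither on $b$ nor on $\Lambda$. This is negligible if $b$ was chosen large enough. As $\eps$ is arbitrary, the proof is complete.
\end{proof}

To return to the fibers, let $\Phi,\Phi'\in\mathcal H_0$ and suppose that $0\le\Theta\le\Phi\1_{\{|x|\le\beta\}}$ and $0\le\Theta'\le\Phi'$. The integrand of \eqref{E:FK} is periodic, so
\begin{equation}\label{E:fold}
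\langle\Theta,K_T\Theta'\rangle\le C\beta^d\langle\Phi,K_T(0)\Phi'\rangle .
\end{equation}

\begin{cor}\label{C:gap}
Under the assumptions of Proposition \ref{P:charge} and for large $\beta$, the energy $E(0)$ is a simple isolated eigenvalue of $H(0)$ with eigenvector $\Psi\ge0$, and $E$ is analytic near $P=0$.
\end{cor}

\begin{proof}
Suppose that along a sequence $\beta\to\infty$ the spectral subspace of $H(0)$ for $[E(0),E(0)+e^{-\beta^2}]$ has dimension at least two. It is invariant under complex conjugation. Rotating a real unit vector into its negative, we find one whose positive and negative parts $\Phi_\pm$ have equal norms. For this vector $\Phi$ and every $T$,
\[Te^{-\beta^2}\ge\langle\Phi,(1-K_T(0))\Phi\rangle=\sum_\pm\langle\Phi_\pm,(1-K_T(0))\Phi_\pm\rangle+2\langle\Phi_+,K_T(0)\Phi_-\rangle,\]
and all terms on the right are nonnegative. Dividing by $T\to0$, we see that $\sqrt2\,\Phi_\pm$ are almost ground states. Propositions \ref{P:charge} and \ref{P:tunnel} and \eqref{E:fold} then give $\langle\Phi_+,K_1(0)\Phi_-\rangle\ge e^{-C\beta}$ along a subsequence, which is a contradiction. The eigenvector can be chosen nonnegative because $K_T(0)$ preserves positivity. After conjugation by $e^{iP\cdot x}$, the operators $H(P)$ form an analytic family of type (B), which gives the last claim.
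\end{proof}

\section{Estimation of the energy band}

For the upper bound on $E(P)$ we modify the ground state by a phase that follows the position of the Polaron. Trial states that estimate this position from the field appear in \cite{LS20} and, for the Pauli--Fierz model, in \cite{Fu26}. We read the position off the electron path instead.

\begin{prop}\label{P:upper}
If the electron is self-trapped and the minimizers are pinned, then $E(P)-E(0)\le|P|^2e^{-\beta S^-+o(\beta)}$ uniformly in $P\in[-\pi,\pi]^d$.
\end{prop}

\begin{proof}
Let $0<a<S^-$, let $L$ be large, and put $T=2L+1$. Fix a smooth probability density $\theta$ supported in $(0,1)$ and let $\theta_L=L^{-1}\theta(\cdot/L)$. For a path $\omega$ on $[0,L]$ and $z\in\Z^d$ define
\[u_z(\omega)=\int_0^L\theta_L(t)\,U_{\varphi^\circ}(\omega_t-z)\,\dd t .\]
Let $\ell(\omega)=z$ if $u_z\ge u_{z'}+\kappa/2$ for all $z'\ne z$. If there is no such $z$, let $\ell(\omega)$ be the integer part of $\omega_0$. Then $\ell(\omega+z)=\ell(\omega)+z$. Since $U_{\varphi^\circ}$ vanishes at infinity, $\ell(\omega)$ lies within a bounded distance of the range of $\omega$.

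Our trial state is
\[\Phi(x)=e^{LE(0)}\,\E_x\big[e^{iP\cdot\ell(X)}M_L(X)\Psi(X_L)\big].\]
It belongs to $\mathcal H_P$, and $|\Phi|\le K_L(0)\Psi=\Psi$, so $\|\Phi\|\le1$. Insert $\Phi$ into \eqref{E:FK} with time $1$, reverse the path that comes from the left factor, and concatenate the three paths. We obtain a path on $[0,T]$ with $X_L\in\Box$. The integrand is invariant under lattice shifts, so we may require $X_0\in\Box$ instead. With $\ell^-=\ell(X_{L-\cdot})$ and $\ell^+=\ell(X_{L+1+\cdot})$ this gives
\begin{equation}\label{E:trial}
e^{-(E(P)-E(0))}\ge\langle\Phi,K_1(P)\Phi\rangle=\int e^{iP\cdot(\ell^+-\ell^-)}\dd\Q_T^\Psi\ge1-\frac{|P|^2}2\int|\ell^+-\ell^-|^2\,\dd\Q_T^\Psi .
\end{equation}

We claim that for large $L$ we have $\ell^+=\ell^-$ whenever $\|g^X-g\|_\G\le1$ for some $g$ with $\A_T(g)\le a$. Choose $\eta>0$ with $a+2\eta^2<S^-$ and $8\eta\|\varphi^\circ\|\le\kappa$. By \eqref{E:near}, the path $g$ comes within distance $\eta$ of at most one of the sets $\tau_z\M_0$. The times at which $\dist(g_t,\M)\ge\eta$ have total length at most $a/c_\eta$. After a translation we may thus assume that $\dist(g_t,\M_0)<\eta$ at all other times. Since $\int\|\dot g_t\|^2\dd t\le a$, it also follows that $\sup_t\|g_t\|$ is bounded independently of $L$.

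For $z\ne0$ let $k_t=\theta_L(t-L-1)(\varphi^\circ-\tau_z\varphi^\circ)$, so that $\|k\|_\G=O(L^{-1/2})$. By \eqref{E:gX} and \eqref{E:pinned},
\begin{align*}
(u_0-u_z)(X_{L+1+\cdot})=(g^X,k)_\G&=\int_0^T\langle g_t,k_t\rangle\,\dd t+O(L^{-1/2})\\
&\ge\kappa-2\eta\|\varphi^\circ\|-O(L^{-1/2}).
\end{align*}
For large $L$ this exceeds $\kappa/2$, uniformly in $z$, and so $\ell^+=0$. The same argument gives $\ell^-=0$, which proves the claim.

Fix such an $L$. By Proposition \ref{P:LDP}, $\Q_T^\Psi(\ell^+\ne\ell^-)\le e^{-\beta a+o(\beta)}$. By \eqref{E:apriori} and Lemma \ref{L:moments}, $\Q_T^\Psi(|\ell^+-\ell^-|>r)\le e^{C\beta-cr}$. Splitting at $r=\beta^2$, we see that the last integral in \eqref{E:trial} is at most $e^{-\beta a+o(\beta)}$. Now let $a\uparrow S^-$.
\end{proof}

\begin{prop}\label{P:lower}
Under the assumptions of Proposition \ref{P:charge} and for large $\beta$,
\begin{equation}\label{E:parabola}
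E(P)-E(0)\le\tfrac12|P|^2\Delta_PE(0)\qquad\text{for all }P.
\end{equation}
If $P$ is fixed and $P\cdot z\notin2\pi\Z$ for all $z\in\Z^d\setminus\{0\}$, then $E(P)-E(0)\ge e^{-\beta S^+-o(\beta)}$.
\end{prop}

For the translation invariant Fröhlich model, a parabolic bound of the type \eqref{E:parabola} is due to Polzer \cite{Po23}.

\begin{proof}
Write a unit vector in $\mathcal H_P$ as $\Phi=s|\Phi|$, with a phase $s$ defined where $\Phi\neq0$, and let $Y_t=(X_t,\xi_t)$. By Lemma \ref{L:CM} and \eqref{E:FK},
\begin{equation}\label{E:phase}
1-\langle\Phi,K_T(P)\Phi\rangle=\big(1-\langle|\Phi|,K_T(0)|\Phi|\rangle\big)+\mathcal D_T(\Phi),
\end{equation}
where
\begin{multline*}
\mathcal D_T(\Phi)=\frac{e^{TE(0)}}2\int_\Box\dd x\ \E_x\mathbf E\Big[e^{-\beta\int_0^TV(X_t)\dd t+\sqrt\beta I(g^X)}\\
\times|\Phi(Y_0)|\,|\Phi(Y_T)|\,|s(Y_0)-s(Y_T)|^2\Big].
\end{multline*}
Both terms on the right of \eqref{E:phase} are nonnegative. For $n\in\mathbb N$, the vector $s^n|\Phi|$ lies in $\mathcal H_{nP}$, and $\mathcal D_T(s^n|\Phi|)\le n^2\mathcal D_T(\Phi)$. Optimizing over $\Phi$ and dividing by $T\to0$ gives $E(nP)-E(0)\le n^2(E(P)-E(0))$. Replace $P$ by $P/n$ and let $n\to\infty$. As the Hessian of $E$ at $0$ is nonnegative, we obtain \eqref{E:parabola}.

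For the second claim, it suffices to show that every sequence $\beta\to\infty$ has a subsequence along which the bound holds with $S^++\eps$ in place of $S^+$. We may assume that $E(P)-E(0)\le1/4$. Take a unit vector $\Phi$ in the spectral subspace of $H(P)$ for $[E(P),E(P)+e^{-\beta^2}]$. By \eqref{E:phase}, $|\Phi|$ is an almost ground state, and for all $T$
\begin{equation}\label{E:DT}
\mathcal D_T(\Phi)\le T\big(E(P)-E(0)+e^{-\beta^2}\big).
\end{equation}
Along a subsequence, $\1_{\{|x|\le r_\beta\}}|\Phi|$ charges some $\varphi\in\M$. Choose $z\ne0$, $T$ and a path $g$ from $\varphi$ to $\tau_z\varphi$ with $\A_T(g)\le S^++\eps$. Let $\gamma=|e^{iP\cdot z}-1|>0$, and divide the unit circle into finitely many arcs of diameter at most $\gamma/2$. For one of these arcs, say $J=J_\beta$, the vector
\[\Theta=\1_{\{|x|\le r_\beta\}}\1_{\{s\in J\}}|\Phi|\]
still charges $\varphi$. Then $\Theta'=\mathcal T_z\Theta\le|\Phi|$ charges $\tau_z\varphi$, and $s\in e^{iP\cdot z}J$ on the support of $\Theta'$. So $|s(Y_0)-s(Y_T)|\ge\gamma/2$ whenever $\Theta(Y_0)\Theta'(Y_T)>0$. By periodicity, as in \eqref{E:fold}, and by Proposition \ref{P:tunnel},
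\[\mathcal D_T(\Phi)\ge c\gamma^2\beta^{-d}\langle\Theta,K_T\Theta'\rangle\ge e^{-\beta(S^++\eps)-o(\beta)} .\]
Comparison with \eqref{E:DT} finishes the proof.
\end{proof}

\section{Finishing the proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T:mass}]
In (a) and in (b) the minimizers are pinned. Letting $P\to0$ in Proposition \ref{P:upper}, and combining the two statements of Proposition \ref{P:lower}, we get
\[e^{-\beta S^+-o(\beta)}\le\Delta_PE(0)\le e^{-\beta S^-+o(\beta)} .\]
This proves (a). In (b) we have $S^-=S^+=S$, and the statement about $E(P)$ follows from the same two propositions. Part (c) is Lemma \ref{L:weak} of the appendix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:holstein}]
Second order perturbation theory gives $\partial_{P_j}^2E(0)\le\beta$, so $\meff\ge1$. For $\lambda<\lambda_c$, Proposition \ref{P:lower} with $S^+=0$ gives $\meff\le e^{o(\beta)}$. In the other cases listed in the theorem, Lemmas \ref{L:one} and \ref{L:three} of the appendix show that Theorem \ref{T:mass}(b) applies, and Lemma \ref{L:three} also gives $S\ge c\lambda$. Applying \eqref{E:near} to the midpoint of $\varphi=\sqrt\lambda\,\psi^2$ and $\tau_z\varphi$, we get $S\le\frac12\|\varphi-\tau_z\varphi\|^2\le\lambda$.

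Finally, let $r(f)=\inf_z\|f-\sqrt\lambda\,\delta_z\|$. Since $h\ge0$, we have $F(f)\ge r(f)^2-\lambda$. Also $e_*\le\mathcal E(\delta_0)=d-\lambda$, so $F-e_*\ge r^2-d$. For $\lambda>2d$, along any path from $\varphi$ to $\tau_z\varphi$ the function $r$ must rise from at most $\sqrt d$ to $\sqrt{\lambda/2}$ and then return. Therefore
\[S\ge4\int_{\sqrt d}^{\sqrt{\lambda/2}}\sqrt{r^2-d}\ \dd r=\lambda-O(\log\lambda).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Z}]
For $V=0$ the minimizer is unique up to translations in $\R^3$ \cite{Li77}. So in both situations $R$ does not depend on the choice of $\varphi\in\M$.

We first bound $Z$ from below. For $f\in\hh$ let
\[\Theta=\1_\Box(x)\,\1_{\{\xi(f)\le2\sqrt\beta\|f\|^2\}}\,W(f)\Omega.\]
The half space has probability at least $1/2$ under $(W(f)\Omega)^2\nu$, so $\Theta$ charges $f$. Also $e^{-\beta\|f\|^2}\Theta\le\Omega$. Along a subsequence of any given sequence, a restriction of $\Psi$ charges some $\varphi\in\M$. For every path $g$ from $f$ to $\varphi$, Proposition \ref{P:tunnel} and \eqref{E:fold} give
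\[\sqrt Z=\langle\Omega,K_T(0)\Psi\rangle\ge e^{-\beta(\|f\|^2+\A_T(g))-o(\beta)} .\]
Hence $Z\ge e^{-\beta R-o(\beta)}$.

For the upper bound we use $Z\le\langle\Omega,K_T(0)\Omega\rangle$, which is the total mass of $\Q_T^\Omega$. By Lemma \ref{L:CM}, $\langle\Omega,M_T(X)\Omega\rangle=\exp(-\beta\int_0^TV(X_t)\dd t+\beta\|Bg^X\|_*^2)$. On $\mathcal B_\delta(g)$ we have, with $k=Bg$,
\[\|Bg^X\|_*^2\le2(g^X,k)_\G-\|k\|_*^2+\delta^2.\]
Repeating the proof of \eqref{E:ball}, summing over $\mathcal N_\beta$ and letting $\delta\to0$, we obtain
\[\limsup_{\beta\to\infty}\tfrac1\beta\log Z\le-\inf_{k\in\G}\big\{\|k_0\|^2+\A_T(k)+\|k_T\|^2\big\}.\]
Let $\eta>0$ and $T>R/c_\eta$. If the expression in braces is at most $R$, then $k$ comes within distance $\eta$ of some $\varphi\in\M$. By \eqref{E:near} the expression is then at least $R-2\eta^2$. This proves \eqref{E:Z}.

For $0<s<1$, the inequality $F(s\varphi)-e_*\le(1-s)^2\|\varphi\|^2$ is strict. Otherwise $\psi>0$ would be an eigenfunction of both $h-2U_\varphi$ and $h-2sU_\varphi$, and $U_\varphi$ would be constant. So $D(\varphi/2,\varphi)<\|\varphi\|^2/4$, and the choice $f=\varphi/2$ gives $R<\|\varphi\|^2$.

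For $V=0$, scaling gives $\|\varphi\|^2=-2e_*$ and $y^{-1}\|f\|^2+e(f)\ge y^2e_*$ for all $y>0$. If $y$ is defined by $\|f\|^2=y^3\|\varphi\|^2$, this becomes $F(f)-e_*\ge\|\varphi\|^2(1-y)^2(y+\frac12)$. Keeping only the radial part of the velocity in the definition of $D$, we find
\[\frac R{\|\varphi\|^2}\ge2\min_{0\le y\le1}\Big\{y^3+3\int_y^1(1-u)\sqrt{u^2+u/2}\ \dd u\Big\}.\]
The minimum is attained at $y=3^{-1/2}$. Replacing the concave square root by its chord shows that the right hand side exceeds $0.885$.
\end{proof}

\section{Appendix: uniqueness of Pekar minimizers}

By Lemma \ref{L:pinned}, the hypothesis of Theorem \ref{T:mass}(b) holds in the cases below as soon as $\mathcal E$ has only one positive centered minimizer. Such a minimizer is even, has a strict maximum at the origin, and solves
\begin{equation}\label{E:EL}
(h+\mu-2\,w*\psi^2)\psi=0,\qquad\mu=\|\sigma_\psi\|^2-e_* .
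\end{equation}

\begin{lemma}\label{L:weak}
In case {\rm(F)}, the positive centered minimizer is unique if $V$ is attractive and $\|V\|_\infty$ is small enough.
\end{lemma}

\begin{proof}
Let $\|V_j\|_\infty\to0$ and let $\psi_j$ be corresponding positive centered minimizers. They form a minimizing sequence for $V=0$. By the proof of Lemma \ref{L:pekar} and by \cite{Li77}, they converge in $L^2$, up to translations, to the radial minimizer $\psi$ for $V=0$. As they are even, no translations are needed. By \eqref{E:EL}, $(\psi_j,\mu_j)\to(\psi,\mu)$ in $H^2\times\R$.

Let $\mathcal L$ be the linearization of \eqref{E:EL} at $\psi$. Its kernel is spanned by the odd functions $\partial_i\psi$ \cite{Le09}, so this Fredholm operator is invertible on even functions. The rescaled solutions $\psi_{\mu'}=\frac{\mu'}\mu\psi(\sqrt{\mu'/\mu}\ \cdot)$ show that $\langle\psi,\mathcal L^{-1}\psi\rangle=-\frac12\partial_{\mu'}\|\psi_{\mu'}\|^2\big|_{\mu'=\mu}\ne0$. So the implicit function theorem applies to \eqref{E:EL} together with $\|\psi\|=1$. For small even $V$ there is only one even solution near $(\psi,\mu)$.
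\end{proof}

For the Holstein model we write $\mathsf t=\langle\psi,h\psi\rangle$ and $J=\sum_x\psi(x)^4$. Then $e_*=\mathsf t-\lambda J<0$, and $\mu=2\lambda J-\mathsf t$ satisfies $\mu>\lambda J>\mathsf t$.

\begin{lemma}\label{L:one}
In the Holstein model with $d=1$, the positive centered minimizer is unique for all but countably many $\lambda$.
\end{lemma}

\begin{proof}
The concave function $\lambda\mapsto e_*$ is differentiable outside a countable set. Where it is, all minimizers have the same $J=-\dd e_*/\dd\lambda$, and so the same $\mu$. Let $\psi_1\ne\psi_2$ be positive centered minimizers, numbered such that $u=\psi_1-\psi_2$ satisfies $u(0)\ge0$. The second variation $\mathcal L=h+\mu-6\lambda\psi_2^2$ is nonnegative on $\psi_2^\perp$. By \eqref{E:EL}, $\mathcal Lu=2\lambda u^2(\psi_1+2\psi_2)$.

The function $u$ is even and somewhere negative. Let $u_1$ and $u_2$ be the restrictions of $\min(u,0)$ to the two half lines. Their supports are not adjacent, so $\langle u_1,\mathcal Lu_2\rangle=0$. Since $u\ge0$ on the outer boundary of each support, $\langle u_i,\mathcal Lu_i\rangle\le\langle u_i,\mathcal Lu\rangle<0$. Thus $\mathcal L$ is negative definite on a two dimensional space, which is impossible.
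\end{proof}

\begin{lemma}\label{L:three}
In the Holstein model, let $d\ge3$ and $\lambda>\lambda_c$, or let $d\geq1$ and $\lambda\ge20d$. Then the positive centered minimizer is unique, and $S\ge c\lambda$ with a universal $c>0$.
\end{lemma}

\begin{proof}
Let $\psi$ be a positive centered minimizer. We first show that
\begin{equation}\label{E:conc}
\psi(0)^2\ge0.847,\qquad\psi(x)^2\le0.0255\quad\text{for }x\ne0 .
\end{equation}
Comparison with $\delta_0$ gives $\mathsf t-\lambda J\le d-\lambda$. For $\lambda\ge20d$ this yields $\psi(0)^2\ge J\ge0.95$, and \eqref{E:conc} follows because $\psi$ is even. So let $d\ge3$ in the first two steps.

\emph{Step 1: symmetry.} Let $\varsigma$ be the reflection in a hyperplane $\{x_i=k/2\}$, $k\in\Z$, or $\{x_i=x_j\}$, and let $u=\psi-\psi\circ\varsigma$. Replace $\psi$ by $\max(\psi,\psi\circ\varsigma)$ on one side and by $\min(\psi,\psi\circ\varsigma)$ on the other. This preserves the norm and $J$. It does not increase $\mathsf t$, and it decreases $\mathsf t$ if $u$ takes opposite signs on an edge within one side. So there is no such edge, and the new function is a minimizer too. Subtracting its equations \eqref{E:EL} at $x$ and $\varsigma x$ shows that if $u$ vanishes at a point of one side, then it vanishes at all neighbours. Hence $u$ is identically zero or has a strict sign on each side.

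If the hyperplane contains the origin, then $u=0$ because $\psi$ is even. Otherwise $u>0$ on the side of the origin. Thus $\psi$ has the symmetries of the cube and decreases in each $|x_i|$. Put
\[\rho=\psi(0)^2,\qquad s=\psi(e_1)/\psi(0),\qquad q=(1-\rho)/\rho.\]
Then $\psi(x)^2\le\rho s^2$ for $x\ne0$, and $s^2\le q/6$.

\emph{Step 2: concentration.} Let $p$ be the return probability of the simple random walk. It decreases with the dimension, so $p\le0.341$ by \cite{Wa39}. The edges at the origin contribute $d\rho(1-s)^2$ to $\mathsf t$. The other edges contribute at least $\rho s^2$ times the capacity of the set $\{|x|\le1\}$, which is $d(1-p)/p$. Hence
\begin{equation}\label{E:cap}
\mathsf t\ge d\rho\,(1-2s+2.93\,s^2).
\end{equation}
We also have $\mathsf t\le dJ$. For $\lambda\le d$ this follows from $\mathsf t<\lambda J$, and for $\lambda>d$ from $\mathsf t\le d-\lambda(1-J)$. Since $J\le\rho^2+\rho s^2(1-\rho)$, we obtain $(1-\rho)(1-s^2)\le2s-2.93\,s^2$. The polynomial $2.53\,s^2-2s+0.4$ is positive, so $1-\rho<0.4$ and $q\le2/3$.

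This bound improves itself. Suppose that $q\le\bar q\le2/3$ and let $\bar s=\sqrt{\bar q/6}$. At the origin, \eqref{E:EL} reads $2\lambda\rho=d(1-s)+\mu$. By $\mu>\mathsf t$ and \eqref{E:cap},
\[\frac{\mu-2\lambda\rho s^2}d=\frac\mu d(1-s^2)-s^2(1-s)\ge\bar\gamma\coloneqq\frac{(1-\bar s^2)(1-2\bar s+2.93\,\bar s^2)}{1+\bar q}-\bar s^2(1-\bar s).\]
So $(h+d\bar\gamma)\psi\le0$ away from the origin. By the maximum principle, $\psi(x)/\psi(0)$ is at most the expectation of $(1+\bar\gamma)^{-n}$, where $n$ is the time the walk from $x$ needs to reach the origin. Let $\pi_n$ be the probability that the first return takes $n$ steps. Two walks from $x$ to the origin form an excursion with a marked interior time, so
\[q\le\sum_n(n-1)\pi_n(1+\bar\gamma)^{-n}\le0.341\max_{n\text{ even}}\,(n-1)(1+\bar\gamma)^{-n}.\]
Four iterations give the following values.
\begin{center}
\begin{tabular}{l|cccc}
$\bar q$ & $2/3$ & $0.40$ & $0.27$ & $0.21$\\ \hline
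lower bound on $\bar\gamma$ & $0.277$ & $0.40$ & $0.49$ & $0.55$\\
new upper bound on $q$ & $0.40$ & $0.27$ & $0.21$ & $0.18$
\end{tabular}
\end{center}
Thus $1-\rho\le0.153$ and $\rho s^2\le0.153/6$, which is \eqref{E:conc}.

\emph{Step 3: coercivity.} On functions that vanish at the origin, \eqref{E:conc} gives
\[h+\mu-2\lambda\psi^2\ge\lambda(0.847^2-0.051)\ge0.666\,\lambda.\]
By the min-max principle the same bound holds on $\psi^\perp$. Let $\psi'\ne\psi$ be a nonnegative unit vector with $\psi'(0)^2\ge0.84$ and $\psi'(x)^2\le0.03$ for $x\ne0$. Let $\vartheta$ be its angle with $\psi$, and let $a$ and $b$ be the orthonormal vectors proportional to $\psi+\psi'$ and $\psi-\psi'$. Then $\psi^2-\psi'^2=2ab\sin\vartheta$. We have $a(0)^2\ge0.84$, $b(0)^2\le1-a(0)^2$, and $a(x)^2\le a(0)^2/28$ for $x\ne0$. Therefore
\[\sum_xa(x)^2b(x)^2\le a(0)^2\big(1-\tfrac{27}{28}a(0)^2\big)\le0.16.\]
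With $\varphi=\sigma_\psi$, this says that $\|\sigma_{\psi'}-\varphi\|^2\le0.64\,\lambda\sin^2\vartheta$. By \eqref{E:square},
\begin{equation}\label{E:coercive}
\mathcal E(\psi')-e_*=\langle\psi',(h+\mu-2\lambda\psi^2)\psi'\rangle-\|\sigma_{\psi'}-\varphi\|^2\ge0.04\,\|\sigma_{\psi'}-\varphi\|^2>0 .
\end{equation}
A second positive centered minimizer would satisfy \eqref{E:conc} and could serve as $\psi'$. This proves uniqueness.

The bound \eqref{E:coercive} applies in particular when $\|\sigma_{\psi'}-\varphi\|\le0.004\sqrt\lambda$. Since $F(f)=\inf_{\psi'\ge0}\{\mathcal E(\psi')+\|f-\sigma_{\psi'}\|^2\}$, it follows that $F(f)-e_*\ge\frac1{26}\|f-\varphi\|^2$ whenever $\|f-\varphi\|\le0.002\sqrt\lambda$. Every path from $\varphi$ to one of its translates has to leave this ball, so $S\ge c\lambda$.
\end{proof}

\end{document}
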